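\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[text={6in,8.6in},centering]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{den}[thm]{Definition}
\newtheorem{oss}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spr}{\operatorname{spr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[Non-uniqueness for fractional porous media equations]{Fractional porous media equations with nonlocal pressure: non-uniqueness of solutions in several dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Cauchy problem for $u_t=\dv(|u|^{m-1}\nabla(-\Delta)^{-s}u)+F$ can have more than one solution in every dimension $d\ge2$. For the Caffarelli--V\'azquez equation ($m=2$) and every $s\in(0,1)$, we construct two nonnegative, compactly supported solutions with zero initial datum and the same source. The solutions and the source are smooth except at one point of space-time, and belong to $C^\alpha$ for all $\alpha<2-2s$. This exponent is optimal. For $F=0$, $s\in(1/2,1)$ and every $m>1$, we construct a bounded datum of bounded variation, nonnegative if $m\ne2$, which has a continuum of entropy solutions. In this range the uniqueness problem posed in \cite{STV} therefore has a negative answer.
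\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with uniqueness for the problem
\begin{equation}\label{P}
\begin{cases}
u_t=\dv\big(|u|^{m-1}\nabla(-\Delta)^{-s}u\big)+F & \text{in }\R^+\times\R^d,\\
u=u_0 & \text{on }\{0\}\times\R^d,
\end{cases}
\end{equation}
where $s\in(0,1)$, $m>1$ and $d\ge2$. It is one of the two standard fractional versions of the porous media equation. For the other one, $u_t+(-\Delta)^s(u^m)=0$, uniqueness is a robust property. The flow is an $L^1$ contraction \cite{DQRV}, and Grillo, Muratori and Punzo \cite{GMP}, adapting the duality method of Pierre \cite{Pi}, proved uniqueness even for measure data and in the presence of a rough weight. We show that no such theory exists for \eqref{P}, already for bounded solutions.

The case $m=2$, $u\ge0$ of \eqref{P} was introduced by Caffarelli and V\'azquez \cite{CV}; see \cite{CSV} for H\"older regularity and \cite{LMS} for the gradient flow structure. Sign-changing solutions were constructed in \cite{BIK}, and nonnegative solutions with measure data, for all $m>1$, in \cite{STV}. If $d=1$ the primitive of $u$ obeys a comparison principle, which gives uniqueness of suitable solutions \cite{BKM,STV2}. For $d\ge2$ the question has remained open, see the introductions of \cite{STV,STV2}. The available results assume regularity: local well-posedness for smooth data \cite{ZXC}, and weak--strong uniqueness for $m=2$ when one of the velocities is Lipschitz \cite{Du,Se}. For nonlinear mobilities, weak--strong uniqueness is known for the Coulomb kernel \cite{CE}, and uniqueness of entropy solutions for force kernels in $L^\infty\cap BV$ \cite{Ch}.

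We prove two results, by independent methods. Theorem \ref{T1} concerns the Caffarelli--V\'azquez equation with a source, for all $s\in(0,1)$. It shows that uniqueness fails, among solutions that satisfy the equation pointwise, at every H\"older exponent below the one required by the weak--strong theory. In particular, uniqueness for this equation cannot follow from an estimate on the difference of two solutions in which a common source cancels, as it does in contraction and duality arguments. Theorem \ref{T2} needs no source. It gives non-uniqueness for all $s\in(1/2,1)$, with nonnegative solutions if $m\neq2$ and with sign-changing solutions if $m=2$. These solutions are limits of viscous approximations and satisfy all entropy inequalities, so the phenomenon differs from the non-entropic shocks of \cite{AA}. Two cases with $F=0$ are \emph{not} decided here: nonnegative solutions for $m=2$, and the range $s\le1/2$.

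The passage from an instability in similarity variables to non-uniqueness in Theorem \ref{T1} follows the program of \cite{JS,Vi,ABC} for fluid equations. The use of the quadratic structure to reduce to a linear problem goes back to Golovkin \cite{Go}, see also \cite{DM}. The new point is the instability itself. Theorem \ref{T2} uses the entropy inequalities of \cite{Kr,Al}. A cascade of fine patterns was used by Bressan \cite{Br}, with a different mechanism, to prove ill-posedness of a hyperbolic system.

\smallskip\noindent{\bf Outline of the paper}. Section 2 contains notation and a spectral lemma, and Section 3 the statements. Theorem \ref{T1} is proved in Section 4 and Theorem \ref{T2} in Section 5. Appendix A deals with the linearized equation, and Appendix B with the viscous approximation.

\section{Preliminary tools}
\noindent\textbf{The velocity.} We set
\[
\gamma:=2-2s,\qquad \Lambda^\gamma:=(-\Delta)^{\gamma/2},\qquad \Gamma(z):=c_{d,s}\,z\,|z|^{-d-\gamma},\qquad f(u):=|u|^{m-1},
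\]
where $c_{d,s}>0$ is such that $\Gamma*u=-\nabla(-\Delta)^{-s}u$, as a principal value if $\gamma\ge1$. The equation becomes
\[
u_t+\dv(f(u)v)=F,\qquad v=\Gamma*u,\qquad \dv v=\Lambda^\gamma u .
\]
We write $\Lambda^\gamma=\Lambda_{\le r}+\Lambda_{>r}$ for the splitting of the singular integral at distance $r$, and $x=(x_1,x')$, $v=(v_1,v')$.

\smallskip\noindent\textbf{Tame operators.} Let $L^1_0$ be the space of integrable functions with zero integral, and let $\spr$ denote the spectral radius. A bounded sequence $(M_j)$ of operators on $L^1_0$ is \emph{tame} if for every $\epsilon>0$ there is $r$ such that, for all large $j$,
\[
M_j=T_j+F_j,\qquad \|T_j\|\le1+\epsilon,\qquad \operatorname{rank}F_j\le r .
\]
An operator is tame if the corresponding constant sequence is. Tameness is preserved by products and by conjugation with invertible isometries. The identity of $L^1_0$ is a strong limit of finite rank operators, so the rank condition may be replaced by the requirement that all $F_j$ map the unit ball into one compact set. The next lemma is in the spirit of \cite{KL}.

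\begin{lem}\label{tame}
Let $(M_j)$ be tame, let $M_j\to M$ strongly, and let $\varrho\ge1$. If $\spr M_j\le\varrho$ for all $j$, then $\spr M\le\varrho$.
\end{lem}
\begin{proof}
For $|\zeta|>\varrho+2\epsilon$ write $\zeta-M_j=(\zeta-T_j)(I-A_j(\zeta))$. The operators $A_j(\zeta)=(\zeta-T_j)^{-1}F_j$ are uniformly bounded and have rank at most $r$. The functions $\det(I-A_j(\zeta))$ are holomorphic, uniformly bounded, free of zeros and equal to $1$ at infinity. By Harnack's inequality they are uniformly bounded away from zero on $|\zeta|=\varrho+3\epsilon$. By the Cayley--Hamilton theorem, on this circle $(I-A_j)^{-1}$ is a polynomial in $A_j$ of degree at most $r$ with bounded coefficients. Cauchy's formula gives $\|M_j^n\|\le C(\varrho+3\epsilon)^n$ with $C$ independent of $j$ and $n$. This bound passes to the strong limit.
\end{proof}

\section{Statements of the main results}
\begin{thm}\label{T1}
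Let $d\ge2$, $s\in(0,1)$ and $m=2$. There exist compactly supported functions $F$ and $u_+,u_-\ge0$ on $[0,1]\times\R^d$ with the following properties.
\begin{itemize}
\item[(i)] They are $C^\infty$ away from $(0,0)$, and belong to $C^\infty([0,1];C^\alpha(\R^d))$ for all $\alpha<2-2s$.
\item[(ii)] Both $u_+$ and $u_-$ solve \eqref{P} with $u_0=0$. The fluxes and their first space derivatives are continuous on $[0,1]\times\R^d$, and the equation holds at every point.
\item[(iii)] $u_+(t)\ne u_-(t)$ for all $t\in(0,1]$.
\end{itemize}
\end{thm}

\begin{oss}\rm
The exponent $2-2s$ is optimal. The difference $w=u_1-u_2$ of two such solutions satisfies, whatever the source,
\[
\tfrac12\tfrac{\mathrm d}{\mathrm dt}\|w\|_{\dot H^{-s}}^2=-\int u_1|\Gamma*w|^2-\int w\,v_2\cdot\Gamma*w\le C\|\nabla v_2\|_\infty\|w\|_{\dot H^{-s}}^2 ,
\]
where the inequality is the commutator estimate of \cite{Du,Se}. Hence they coincide if $u_2\in L^1(0,1;C^\alpha)$ for some $\alpha>2-2s$.
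\end{oss}

For the second result let $\eta^\pm(u,k)=(u-k)_\pm$, $\dot\eta^\pm=\pm\one_{\{\pm(u-k)>0\}}$ and $q^\pm(u,k)=\dot\eta^\pm\,(f(u)-f(k))$.

\begin{den}\label{ent}
Let $s\in(1/2,1)$ and $F=0$. A function $u\in L^\infty(\R^+;L^1\cap L^\infty)$ is an entropy solution of \eqref{P} if, for both signs and all $k\in\R$, $r>0$ and $0\le\varphi\in C^\infty_c([0,\infty)\times\R^d)$,
\[
\iint\Big\{\eta^\pm\varphi_t+q^\pm v\cdot\nabla\varphi-f(k)\big[\eta^\pm\Lambda_{\le r}\varphi+\dot\eta^\pm\varphi\,\Lambda_{>r}u\big]\Big\}+\int\eta^\pm(u_0,k)\,\varphi(0)\ge0 .
\]
\end{den}
Taking $|k|$ large shows that entropy solutions are distributional solutions, as in \cite{STV,BIK}.

\begin{thm}\label{T2}
Let $d\ge2$, $s\in(1/2,1)$, $m>1$ and $F=0$. There is a compactly supported $u_0\in L^\infty\cap BV(\R^d)$ such that, for every $T>0$, problem \eqref{P} has a continuum of entropy solutions which are pairwise different on $(0,T)$. Each of them is a vanishing viscosity limit, along data that converge to $u_0$ in $L^\infty\cap BV$. If $m\ne2$, the datum and the solutions are nonnegative.
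\end{thm}

\section{Non-uniqueness for the Caffarelli--V\'azquez equation}
\subsection{Main ideas in the proof}
Set
\[
B_Uw:=-\dv(U\,\Gamma*w+w\,\Gamma*U),
\]
so that the equation reads $u_t=\frac12B_uu+F$. The functions $\bar u\pm w$ solve it with a common source exactly when $w_t=B_{\bar u}w$. We therefore look for a time-periodic background $U\ge0$ for which this linear equation is unstable.

One may think of $w$ as a charge and of $U$ as a conductor that can be switched on and off. A conductor placed near a pair of opposite charges becomes polarized, and the pair loses no charge in the process. Other conductors then carry the new charges to the old ones of the same sign, which is possible because $d\ge2$. This is the principle of the electrostatic doubler. We realize the cycle only as a strong limit, and Lemma \ref{tame} turns it into a true instability.

\subsection{The linearized equation}
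Let $U(\tau,y)\ge0$ be smooth, $1$-periodic in $\tau$ and compactly supported in $y$. For $\beta\ge0$ put $V=\Gamma*U-\beta y$ and consider
\begin{equation}\label{lin}
W_\tau=B_UW+\beta\dv(yW)=-\dv(U\,\Gamma*W+VW).
\end{equation}
Let $\Gamma_r(z)=\Gamma(z)\chi_0(|z|/r)$, where $\chi_0\ge0$ is smooth, nonincreasing, compactly supported and equal to $1$ near $0$. The operator $\mathcal K_rw:=-\dv(U\,(\Gamma-\Gamma_r)*w)$ maps bounded sets of $L^1$ to bounded sets of $C^1$ with fixed support, so it is compact. The following lemma is proved in Appendix A.

\begin{lem}\label{linear}
{\rm(i)} Data in $C_c^\infty$ give smooth, compactly supported solutions of \eqref{lin}. The solution operators $M(\tau,\sigma)$ extend to a strongly continuous family on $L^1$ which preserves the integral. Their norm is at most $e^{C(\tau-\sigma)}$, where $C$ depends only on $d$, $s$ and a bound for $U$ in $C^2\cap W^{1,1}$.

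{\rm(ii)} There are operators $M^r(\sigma)$, $0\le\sigma\le1$, which preserve the integral and have norm at most $\exp(C_{d,s}\|D^2U\|_\infty r^{2-\gamma})$, such that
\begin{equation}\label{duh}
M(1,0)=M^r(1)+\int_0^1M(1,\sigma)\,\mathcal K_r(\sigma)\,M^r(\sigma)\dd\sigma .
\end{equation}

{\rm(iii)} Let $k\in2\mathbb N$, $A>0$ and $\phi\in C^\infty(\R^d)$. For smooth solutions supported in a given ball, $g=e^\phi(1-\Delta)^{k/2}W$ satisfies
\begin{equation}\label{gar}
\tfrac12\tfrac{\mathrm d}{\mathrm d\tau}\|g\|_2^2\le\int(V\cdot\nabla\phi+C_k-AU)|g|^2+C\|W\|_1^2 ,
\end{equation}
where $C_k$ is independent of $A$ and $\phi$.
\end{lem}
The integral in \eqref{duh} maps the unit ball into the closed convex hull of a compact set. Hence $M(1,0)$ is tame.

\subsection{An unstable background}
\begin{pro}\label{unst}
There are nonnegative $U_1,\dots,U_J\in C_c^\infty(\R^d)$ such that $e^{B_{U_J}}\cdots e^{B_{U_1}}$ has spectral radius larger than $1$ on $L^1_0$.
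\end{pro}
\begin{proof}
Let $\mathcal S_0$ be the set of all such products, and suppose that each has spectral radius at most $1$. Let $\mathcal S_{k+1}$ be the semigroup generated by $\mathcal S_k$ and by the contractions which are strong limits of tame sequences in $\mathcal S_k$. By induction all elements of $\mathcal S_k$ are tame. Approximating each factor of a product and using Lemma \ref{tame}, we see that they all have spectral radius at most $1$. We call these operators \emph{attainable}. In finitely many steps we reach one with an eigenvalue larger than $1$. Strong convergence needs to be checked only on $w\in C_c^\infty\cap L^1_0$.

\smallskip\emph{Step 1: linear maps.} Let $U$ be even and vanish near $0$, and let $U_R=R^\gamma U(\cdot/R)$. The operators $e^{B_{U_R}}$ are conjugate to $e^{B_U}$ by dilations, so they form a tame sequence as $R\to\infty$. We have $\Gamma*U_R\to Ax$ in $C^1_{\rm loc}$, where
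\[
A=c_{d,s}\int\Big(I-(d+\gamma)\frac{y\otimes y}{|y|^2}\Big)\frac{U(y)}{|y|^{d+\gamma}}\dd y .
\]
Since $w$ has zero integral, $|\nabla^j\Gamma*w|\le CR^{-d-\gamma-j}$ on the support of $U_R$, and so $\|\dv(U_R\,\Gamma*w)\|_1\le C/R$. By Duhamel's formula, $e^{B_{U_R}}$ converges strongly to the push-forward by $e^A$. Concentrating $U$ at the points $\pm e_i$, we obtain in the limit every matrix $A=\sum_it_i(I-(d+\gamma)e_i\otimes e_i)$ with $t_i\ge0$. Solving for the $t_i$, we find that the push-forward by $\operatorname{diag}(e^{l_1},\dots,e^{l_d})$ is attainable whenever
\begin{equation}\label{cone}
\gamma l_i+l_1+\dots+l_d\le0\quad\text{for all }i .
\end{equation}

\emph{Step 2: the heat flow.} Let $U$ be even and equal to $1$ near $0$, and now let $U_R=U(\cdot/R)$. By scaling, $\|e^{tB_{U_R}}\|\le\exp(CtR^{-\gamma})$. Let $H_t$ be the kernel of $e^{-t\Lambda^\gamma}$ and $g=H_t*w$. Then
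\[
(B_{U_R}+\Lambda^\gamma)g=(1-U_R)\Lambda^\gamma g-\nabla U_R\cdot\Gamma*g-\dv(g\,\Gamma*U_R)\to0\quad\text{in }L^1,
\]
locally uniformly in $t\ge0$. Indeed $|\Gamma*g|\le C|x|^{1-d-\gamma}$, $|x||\nabla g|\in L^1$, and $\Gamma*U_R$ vanishes at $0$ and has Lipschitz constant $CR^{-\gamma}$. Hence $e^{-t\Lambda^\gamma}$ is attainable.

\smallskip\emph{Step 3: sorting the charges.} Let $U$ vanish near the $x_1$-axis. Let $\Psi_\epsilon$ be the flow of $\Gamma*U$ at time $\epsilon$, and put $b(x_1)=(\Gamma*U)_2(x_1e_1)$. Let $L_\epsilon$ multiply $x'$ by $\epsilon^2$. Let $L'_\epsilon$ multiply $x_2$ by $\epsilon^{-1}$ and the other coordinates by $\epsilon^3$. Both maps satisfy \eqref{cone}, and
\[
L'_\epsilon\Psi_\epsilon L_\epsilon(x)\to b(x_1)e_2\quad\text{as }\epsilon\to0 .
\]
The support of $L_{\epsilon\#}w$ stays at a positive distance from that of $U$. By Duhamel's formula, $e^{\epsilon B_U}L_{\epsilon\#}w=(\Psi_\epsilon L_\epsilon)_\#w+O(\epsilon)$ in $L^1$. The operators $e^{-t\Lambda^\gamma}L'_{\epsilon\#}e^{\epsilon B_U}L_{\epsilon\#}$ have norm at most $e^{C\epsilon}$ and therefore show that the contraction
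\begin{equation}\label{sort}
w\mapsto\int w(x)\,H_t(\cdot-b(x_1)e_2)\dd x
\end{equation}
is attainable. Now choose
\[
U=r^{\gamma-1}\big[\chi_+(x_1)\,\omega(x'/r+e_2)+\chi_-(x_1)\,\omega(x'/r-e_2)\big],
\]
with $0\le\chi_\pm\in C_c^\infty(\R)$ and a radial bump $\omega\ge0$ supported in $B_{1/2}$. As $r\to0$, $b$ converges pointwise to $\chi_+-\chi_-$, if $\omega$ is suitably normalized. The operator \eqref{sort} is strongly continuous under a.e.\ convergence of $b$. So we may take $b=\one_E-\one_{\R\setminus E}$, where $E=(0,2)\cup(3,\infty)$. Put
\[
Q_i(w)=\int_{\{x_i\in E\}}w,\qquad w_i=H_t(\cdot-e_i)-H_t(\cdot+e_i).
\]
We have shown that $P_1w:=Q_1(w)\,w_2$ is attainable. By symmetry, so is $P_2w:=Q_2(w)\,w_1$.

\smallskip\emph{Step 4: polarization.} Let $\mu=\delta_{e_1}-\delta_{-e_1}$. Then $(\Gamma*\mu)_1>0$ in a small ball centered at $3e_1$. Take $U$ supported in that ball, with $U(3e_1)>0$. Let $\Psi_\sigma$ be the flow of $\Gamma*U$ and put $\mathcal Iw=-\dv(U\,\Gamma*w)$. If $w$ is supported near $\{\pm e_1\}$ and $\tau$ is small,
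\[
e^{\tau B_U}w=\Psi_{\tau\#}w+\int_0^\tau e^{(\tau-\sigma)B_U}\,\mathcal I\,\Psi_{\sigma\#}w\dd\sigma .
\]
As $t\to0$, $w_1$ converges weakly to $\mu$, and its $L^1$ norm away from $\pm e_1$ tends to zero. Hence
\[
\lim_{t\to0}Q_1(e^{\tau B_U}w_1)=1+\tau Q_1(\mathcal I\mu)+o(\tau),\qquad Q_1(\mathcal I\mu)=\int_{\{x_1=3\}}U\,(\Gamma*\mu)_1\dd x'>0 .
\]
Fix $\tau$ and then $t$ so that $\kappa:=Q_1(e^{\tau B_U}w_1)>1$. Let $\tilde U$ be obtained from $U$ by exchanging $x_1$ and $x_2$. The attainable operator $P_2e^{\tau B_{\tilde U}}P_1e^{\tau B_U}$ maps $w_1$ to $\kappa^2w_1$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
\emph{Step 1: similarity variables.} Let $U^0=\sum_j\chi_j(\tau)U_j$. Here the $\chi_j\ge0$ are smooth and $1$-periodic, with mean one and with disjoint supports arranged in increasing order in $(0,1)$. The period map $M_0$ of \eqref{lin} for $U^0$ and $\beta=0$ is the product in Proposition \ref{unst}. Fix $1<\varrho<\spr M_0$.

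Given $\beta\in(0,1)$, choose $R$ such that $U^0$ is supported in $B_{R/2}$ and $\beta R/2\ge\|\Gamma*U^0\|_\infty+2$. Let $\omega$ be smooth, radially nonincreasing, positive in $B_R$ and zero outside, with $\|\omega\|_{C^2\cap W^{1,1}}+\|\Gamma*\omega\|_{C^1}\le\beta$. Let $M_\beta$ be the period map for $U=U^0+\omega$ and this $\beta$. Note that
\begin{equation}\label{in}
V\cdot y\le-|y|\quad\text{for }|y|\ge R/2 .
\end{equation}
By Duhamel's formula, $M_\beta(1,\sigma)\to M_0(1,\sigma)$ strongly as $\beta\to0$, uniformly in $\sigma$. So for fixed $r$, along a sequence $\beta\to0$, the integrals in \eqref{duh} map the unit ball into one compact set, up to errors of norm $O(\beta)$. The sequence $(M_\beta)$ is thus tame. By Lemma \ref{tame} we can fix $\beta$ such that $M=M_\beta$ satisfies $\spr M>\varrho>e^{(d+\gamma)\beta}$.

\smallskip\emph{Step 2: a smooth eigenfunction.} Since $M$ is tame, its essential spectral radius is at most $1$. It therefore has an eigenvalue $z$ with $|z|=\spr M$, which is a pole of the resolvent. Outside $B_R$, \eqref{lin} is a continuity equation, and by \eqref{in} the quantity $\int_{|y|>R}|W|$ does not increase. Hence the subspace $\mathcal X\subset L^1_0$ of functions supported in $\overline B_R$ is invariant and contains the eigenfunctions for $z$.

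In \eqref{gar} take $\phi=A'|y|^2$. By \eqref{in}, and since $U>0$ on $\overline B_{R/2}$, the bracket is negative on $\overline B_R$ if first $A'$ and then $A$ are large. For a norm $\|\cdot\|_{(k)}$ equivalent to that of $H^k$, we get
\begin{equation}\label{LY}
\|Mw\|_{(k)}\le\|w\|_{(k)}+C\|w\|_1\qquad\text{for smooth }w\in\mathcal X .
\end{equation}
By density there is a smooth $w_0\in\mathcal X$ such that $w_\zeta=(\zeta-M)^{-1}w_0$ satisfies $\|w_\zeta\|_1\to\infty$ as $\zeta\to z$. For $|\zeta|>|z|$, \eqref{LY} shows that the Neumann series for $w_\zeta$ converges in every $H^k$, and that
\[
(|\zeta|-1)\|w_\zeta\|_{(k)}\le\|w_0\|_{(k)}+C\|w_\zeta\|_1 .
\]
A subsequence of $w_\zeta/\|w_\zeta\|_1$ thus converges to a smooth eigenfunction. Extend the corresponding solution to $\tau<0$ by $W(\tau-1)=z^{-1}W(\tau)$, and take its real or imaginary part. This gives a real solution $W$ of \eqref{lin}, supported in $\overline B_R$, with $W(0)\ne0$. All its derivatives are $O(|z|^\tau)$ as $\tau\to-\infty$. By forward uniqueness, $W(\tau)\neq0$ for all $\tau\le0$.

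We claim that $|W|\le C|z|^\tau U$. This is clear in $B_{R/2}$. For $R/2\le|y|\le R$ we have $U=\omega$ and $|W_\tau+\dv(VW)|\le C|z|^\tau(\omega+|\omega'|)$. By \eqref{in}, backward characteristics reach $\partial B_R$, where $W=0$, with radial speed at least $1$. Hence $|W|\le C|z|^\tau\int_{|y|}^R(\omega+|\omega'|)\le C|z|^\tau\omega$.

\smallskip\emph{Step 3: conclusion.} For $t\in(0,1]$ put $\tau=-1/t$, $L=e^{\beta\tau}$ and
\[
\bar u=t^{-2}L^\gamma\,U(\tau,x/L),\qquad w=\epsilon L^{-d}\,W(\tau,x/L).
\]
By \eqref{lin} and scaling, $w_t=B_{\bar u}w$. Since $|z|^\tau\le L^{d+\gamma}$, we have $|w|\le\bar u$ for small $\epsilon$. Then $u_\pm=\bar u\pm w$ are nonnegative and distinct, and both solve \eqref{P} with
\[
F=\bar u_t-\tfrac12B_{\bar u}\bar u-\tfrac12B_ww .
\]
Each time derivative of $u_\pm$, of $F$, and of the gradients of the fluxes has the form $t^{-N}L^\gamma Z(\tau,x/L)$, where $Z$ is supported in $\overline B_R$ and bounded with all its derivatives. Its $C^\alpha$ norm is $O(t^{-N}e^{-\beta(\gamma-\alpha)/t})$, and its support shrinks to the origin. Extending everything by zero at $t=0$ completes the proof.\qed

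\section{Non-uniqueness without a source}
In this section $0<\gamma<1$. Let $a=2$, and let $b=1$ if $m\ne2$ and $b=-1$ if $m=2$. If $m<2$ we replace $(f,\Gamma)$ by $(-f,-\Gamma)$, which does not change the products $f(u)v$ and $q^\pm v$. Then $f$ is convex on $[b,3]$. Write $\sigma(k,k')$ for the slope of its chord. The speed $c:=\sigma(a,b)$ satisfies $0\ne c<f'(a)$.

\subsection{Main ideas in the proof}
Near a point where $v=e_1$, the equation is close to the family of conservation laws
\begin{equation}\label{fr}
z_t+f(z)_{x_1}=0,
\end{equation}
with $x'$ as a parameter. Weak shocks running into a strong shock can imprint on it any corrugation at any time. A perturbation of size $h$ shifts a corrugation sideways by about $h^{2-\gamma}$ in a time of order $h$. Since $\gamma<1$, a corrugation with this period is not yet dissipated at that time.

At each scale $h_n$ we imprint such a corrugation in a window, and later add a second one. If the first has not moved, both persist. If it has moved by half a period, they cancel. The window is surrounded by a much coarser corrugation, which is insensitive to these shifts. In the first case the shock looks planar on average and generates no transverse velocity. In the second case the flat window acts as a dipole, whose field shifts the corrugation of the next larger scale by half a period. Each of the two alternatives thus reproduces itself from scale to scale.

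\subsection{The initial data}
We fix a small $\lambda>0$ and a large integer $j_0$ depending on $\lambda$. Constants $K$ depend only on $d,s,m$. Constants $C$ and the symbols $O$, $o$, $\asymp$ may also depend on $\lambda$. For $n\ge j_0$ set
\[
h_n=\lambda^n,\quad t_n=n^5h_n,\quad a_n=a+n^{-2},\quad\delta_n=a_{n-1}-a_n,\quad c_n=\sigma(a_n,b),\quad\sigma_n=\sigma(a_{n-1},a_n),
\]
and $I_n=[t_{n+1}+n^4h_n,\,t_n-n^4h_n]$. Define $\xi$ by $\xi(0)=0$ and $\xi'=c_n$ on $(t_{n+1},t_n)$.

\smallskip\noindent\textbf{Staircases.} Given numbers $Y_l=O(l^3h_l)$, let $z$ be the entropy solution of \eqref{fr} with datum
\begin{equation}\label{stair}
z_0=b+(a-b)\one_{\{x_1<0\}}+\sum_{l>j_0}\delta_l\one_{\{x_1<\xi(t_l)-\sigma_lt_l+Y_l\}} .
\end{equation}
The speeds $\sigma_l$ are nonincreasing in $l$ and exceed $\xi'$ by a fixed amount, and $Y_l=o(t_l)$. So the \emph{weak shocks} in the sum travel with speeds $\sigma_l$ and do not meet. The $l$-th one is absorbed by the \emph{main shock}, which issues from $0$, at a time $t_l+O(l^3h_l)$. For $t\in I_n$ the main shock joins $a_n$ to $b$. By conservation of mass it then lies at $\xi(t)+X_n$, where
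\begin{equation}\label{XY}
(a_n-b)X_n=\sum_{l>n}\delta_lY_l .
\end{equation}
For all $t\le t_{n-1}$ it lies within $Ch_n$ of $\xi(t)$. Conversely, any $X_n=O(h_n)$ determine such $Y_l$ through \eqref{XY}. We now choose the $X_n$ as functions of $x'$.

\smallskip\noindent\textbf{Corrugations.} The annuli $\Omega_\nu=\{e^{-\sqrt{\nu+1}}<|x'|<e^{-\sqrt\nu}\}\subset\R^{d-1}$ are called \emph{cells}. Those with $|x'|\asymp h_n$ have width $\asymp h_n/n$. The \emph{window} $\W_n$ is the union of the cells with $\nu\equiv n\pmod2$ contained in $\{h_n<|x'|<(1+\lambda)h_n\}$. Put
\begin{equation}\label{ell}
D_n=\tfrac1{12}(a-b)\lambda^4h_n^2|\W_n|,\qquad \ell_n=2\,|c\,\partial_1\Gamma_2(e_1+e_2)|\,D_{n+1}h_n^{-d-\gamma}t_n .
\end{equation}
Then $D_n\asymp h_n^{d+1}$, $D_{n+1}/D_n\to\lambda^{d+1}$ and $\ell_n\asymp t_nh_n^{1-\gamma}$. Let $\psi$ be $1$-periodic, with $\psi(\theta)=(1-8|\theta|)_+$ for $|\theta|\le\frac12$. Define the phases
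\[
\theta_n=|x'|/\ell_n\ \text{ on }\W_n,\qquad\theta_n=\nu\sqrt2\ \text{ on every other cell }\Omega_\nu .
\]
On the cells contained in $\{h_n/n<|x'|<nh_n\}$ set
\begin{equation}\label{X}
X_n=\begin{cases}h_n+\lambda^2h_n\psi(\theta_n)&\text{if }\nu\equiv n\pmod 2,\\
\lambda^2h_{n+1}\big[\psi(\theta_{n+1})-\psi(\theta_{n+1}-\frac12)\big]&\text{otherwise,}\end{cases}
\end{equation}
and set $X_n=0$ elsewhere. All $Y_l$ are constant on each cell, except for $Y_{j-1},Y_j,Y_{j+1}$ on $\W_j$. There $\delta_lY_l$ has oscillation at most $K\lambda^2h_j$ and slope $O(h_j/\ell_j)$. Our datum is
\[
u_0=z_0\one_{\{|x_1|<1,\,|x'|<1\}}+u_*,
\]
where $u_*\ge0$ is a smooth radial bump centered on the $x_1$-axis, supported outside $B_2$, and chosen so that $\Gamma*u_0(0)=e_1$.

For large $N$ and $\iota\in\{0,1\}$, define $u_0^{N,\iota}$ in the same way and with the same $u_*$, but change $\theta_j$ on $\W_j$ for all $j>N$: it becomes $\nu\sqrt2$ if $\iota=0$, and $\frac14$ if $\iota=1$. In all cases the total variation of $X_n$ is at most $n^Ch_n^{d-2+\gamma}$, which is summable. Only the terms $l\ge N$ of \eqref{stair} are changed. Hence $u_0\in BV$ and
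\begin{equation}\label{conv}
u_0^{N,\iota}\to u_0\quad\text{in }L^\infty\cap BV\ \text{ as }N\to\infty .
\end{equation}

From now on $u$ is any entropy solution with datum $u_0^{N,\iota}$ which is radial in $x'$, and whose $L^1$ and $L^\infty$ norms do not exceed those of the datum. The symbols $z,X_n,Y_l$ refer to this datum. We write $\hat z,\hat X_n$ for the same objects when all phases equal $\nu\sqrt2$.

\subsection{Comparison with step functions}
We work \emph{at scale} $n\le N$, with $h=h_n$, $\ell=\ell_n$ and $t\le t_{n-1}$. We use only the $O(n^2)$ cells that meet $\{2h^2\le|x'|\le nh\}$. The symbol $o$ refers to $n\to\infty$ and is uniform in $N,\iota,u,t$. A quantity is \emph{negligible} if its absolute value, or its $L^1$ norm, summed over these cells, is $o(h^d)$.

Split $\Gamma$ at a radius $r$. The inner part contributes $O(r^{1-\gamma})$ to $v$. By the equation, the contribution of the outer part is Lipschitz in $(t,x)$ with constant $Cr^{-\gamma}$. So $v$ is H\"older continuous with exponent $1-\gamma$. Moreover $v(0,0)=e_1+O(t_N^{1-\gamma})$. It follows that
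\begin{equation}\label{hol}
|v-e_1|\le Cn^6h^{1-\gamma}\qquad\text{for }t\le t_{n-1},\ |x|\le5n^6h .
\end{equation}
Letting $r\to\infty$ in Definition \ref{ent} gives, for $k\in[b,3]$ and Lipschitz $\varphi\ge0$ with compact support,
\begin{equation}\label{ei}
\Big[\int\eta^\pm\varphi\Big]_\tau^t\le\int_\tau^t\!\!\int(\eta^\pm\varphi_t+q^\pm v\cdot\nabla\varphi)+C\int_\tau^t\|\Lambda^\gamma\varphi\|_1 .
\end{equation}
This holds when $\tau,t$ are $0$ or Lebesgue points of $t\mapsto u(t)$. Any other time at which we evaluate $u$ is tacitly replaced by a Lebesgue point arbitrarily close to it. For such $k$ we have $|q^\pm v_1|\le C_0\eta^\pm$. Fix a weight $\chi(t,x_1)\in[0,1]$ which equals $1$ for $|x_1|\le2n^6h$, vanishes for $|x_1|\ge4n^6h$, and satisfies $\chi_t+C_0|\chi_{x_1}|\le0$.

A \emph{step function} over a cell $\Omega$ is a function $Z(t,x)$, nonincreasing in $x_1$, with $O(n)$ values in $[b,3]$. The values are separated by ordered Lipschitz graphs $x_1=S(t,x')$, which may merge, and on which
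\begin{equation}\label{slope}
|\nabla'S|\le Cn^3h/\ell,\qquad|v'\cdot\nabla'S|\le\tfrac12 .
\end{equation}
When a staircase is used as a step function, we let the shocks $l>2n$ be absorbed from the start. This changes it by $O(t_{2n})$ in $L^1(\mathrm dx_1)$, which is negligible.

\begin{lem}\label{stab}
Let $Z$ be a step function over $\Omega$, and let $\mathcal E^\pm=\int_{\R\times\Omega}(u-Z)_\pm\chi$. Then
\begin{equation}\label{res}
\mathcal E^\pm(t)\le\mathcal E^\pm(\tau)+\int_\tau^t\!\!\int_\Omega\sum_S[Z]\,\big|\partial_tS-\sigma+\sigma v'\cdot\nabla'S\big|+n^Ch^{d+(1-\gamma)^2}.
\end{equation}
The sum runs over the jumps of $Z$, with size $[Z]>0$ and chord slope $\sigma$.
\end{lem}
\begin{proof}
Let $Z=k_j$ for $S_j<x_1<S_{j+1}$. Use \eqref{ei} with $k=k_j$ and
\[
\varphi_j=\chi\,\chi_\Omega(x')\,[H(x_1-S_j)-H(x_1-S_{j+1})],
\]
and sum over $j$. Here $H$ is a smooth monotone approximation of the Heaviside function, and $\chi_\Omega\in C_c^\infty(\Omega)$ approximates $\one_\Omega$. The derivatives of $\chi$ give a nonpositive term. Those of $\chi_\Omega$ give at most $n^Ch^{d+1-\gamma}$, by \eqref{hol}. Since $\gamma<1$,
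\[
\|\Lambda^\gamma\varphi_j\|_1\le C\big(\ell^{-\gamma}\|\varphi_j\|_1+\ell^{1-\gamma}\|\nabla\varphi_j\|_1\big)\le n^Ch^d\ell^{-\gamma},
\]
and $t_{n-1}\ell^{-\gamma}\le n^Ch^{(1-\gamma)^2}$.

It remains to consider the terms with $H'$. They telescope where graphs coincide. A jump from $k$ on the left to $k'<k$ on the right contributes
\[
\chi\chi_\Omega H'(x_1-S)\big\{v_\perp(\Delta q-\sigma\Delta\eta)+(\sigma v_\perp-\partial_tS)\Delta\eta\big\},\qquad v_\perp=v_1-v'\cdot\nabla'S,
\]
where $\Delta\eta=\eta^\pm(u,k')-\eta^\pm(u,k)$ and $\Delta q$ is defined likewise. We have $v_\perp>0$ near the graph, and $|\Delta\eta|\le[Z]$. The quantity $\Delta q-\sigma\Delta\eta$ vanishes for $u\notin(k',k)$. Otherwise it equals $f(u)$ minus the chord, so it is nonpositive. Finally we replace $v_1$ by $1$, using \eqref{hol}.
\end{proof}

We call the integral in \eqref{res} the \emph{residual}. It vanishes for solutions of \eqref{fr} which are \emph{flat}, that is, independent of $x'$ on each cell.

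\begin{lem}\label{sand}
Let $Z^-\le Z\le Z^+$ solve \eqref{fr} over a family of cells. Suppose that $Z^\pm$ are step functions with negligible residuals and that $(u-Z)\chi$ is negligible at time $\tau$. Then $(u-Z^+)_+\chi$ and $(u-Z^-)_-\chi$ are negligible at later times. If $Z^+-Z^-$ is supported in $\{\chi=1\}$, the integrals $\int_{\R\times\Omega}(u-Z)\chi$ are negligible too.
\end{lem}
\begin{proof}
The first claim is Lemma \ref{stab}. For the second, $\int(u-Z)\chi\le\int(u-Z^-)_+\chi-\int(Z-Z^-)$. The last integral is constant in time, so Lemma \ref{stab} gives the upper bound. The lower bound follows in the same way from $Z^+$.
\end{proof}

\subsection{The transverse velocity}
By symmetry,
\[
v'(x)=\int G(x,y)u(y)\dd y,\qquad G(x,y)=\tfrac12\big[\Gamma'(x-y)-\Gamma'((x_1,-x')-y)\big].
\]
For $|x'|\le2h$ we have $\int|G|\dd y\le Ch^{1-\gamma}$, and $|G|\le Ch|x-y|^{-d-\gamma}$ when $|x-y|\ge8h$. The kernel $G$ annihilates bounded functions of $y_1$ alone. Bounded negligible functions contribute $o(h^{1-\gamma})$. So do the region $|x-y|\ge nh/2$ and the thin cylinder $|y'|<2h^2$.

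\begin{lem}\label{crude}
For $t\le t_{n-1}$, $|x_1|\le n^6h$ and $|x'|\le2h$,
\begin{equation}\label{vb}
|v'|\le Ch^{1-\gamma}\big[(1+|x_1-\xi(t)|/h)^{-1}+o(1)\big].
\end{equation}
In this region the second condition in \eqref{slope} follows from the first. Over $\W_n\cup\W_{n+1}$ the weak shocks of $z$ have negligible residual. So does a main shock of a solution of \eqref{fr} with slope $O(h/\ell)$, during a time $O(n^4h)$.
\end{lem}
\begin{proof}
Apply Lemma \ref{sand} with $Z=z$ and with the flat staircases $Z^\pm$ in which every $Y_l$ is replaced by its supremum or infimum over the cell. Let $p$ equal $a$ for $y_1<\xi(t)$ and $b$ otherwise. For $|y_1|\le2n^6h$ and $|y'|\le nh$ we obtain, up to a negligible function,
\[
|u-p|\le C\one_{\{|y_1-\xi|\le Ch\}}+Cn^{-2}.
\]
Since $v'=\int G\,(u-p)$, this gives \eqref{vb}.

The other claims follow from $h^{1-\gamma}/\ell\asymp1/t_n$. First, $|v'||\nabla'S|\le Cn^3h/t_n\to0$. Next, each residual in the statement is at most $Ch^d/t_n$ times the time integral of the bracket in \eqref{vb} along the shock. This integral is $o(t_n)$, because the $l$-th weak shock is at distance at least $(t_l-t)/C-Cn^3h$ from $\xi(t)$, and $n^4h=o(t_n)$.
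\end{proof}

Call a bounded family \emph{weakly negligible} if it tends to zero weakly$^*$ in the variables $(x-\xi(t)e_1)/h$. The pairs $(\nu\bmod2,\ \nu\sqrt2\bmod1)$ are equidistributed along long blocks of consecutive integers. Hence, for $t\in I_n$, in the \emph{layer} $|x_1-\xi|<2h_n$ the function $\hat z$ differs from a function of $(t,x_1)$ by a weakly negligible term.

For a function $S$ on $\W_j$ and a test function $\Phi$, write
\begin{gather*}
\langle S\rangle_j=(a-b)\big(\one_{\{x_1<\xi+S\}}-\one_{\{x_1<\xi\}}\big)\one_{\W_j}(x'),\\
\|\Phi\|_n=\sup_{|x'|\le h_n/2}\big(h_n^{-1}|\Phi|+|\nabla\Phi|+h_n|D^2\Phi|\big).
\end{gather*}
The function $\psi-\psi(\cdot-\frac12)$ has mean $0$ and mean square $\frac16$. Equidistribution and Taylor's formula in $x_1$ therefore give, for large $j$,
\begin{equation}\label{dip}
\Big|\int\Phi\,\langle\hat X_{j-1}\rangle_j-D_j\,\partial_1\Phi(\xi e_1)\Big|\le K\lambda D_j\|\Phi\|_{j-1}.
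\end{equation}

We also need the following observation. Let $g$ be radial in $x'$ and supported over $\W_j$, with $j-n\ge1$ fixed. Suppose that, up to negligible errors, over each cell $g$ has zero integral, is bounded by $K$, and is supported in an $x_1$-interval of length $\Delta\asymp h$. Then, for large $n$,
\begin{equation}\label{zero}
\Big|\int\Phi g\Big|\le K\Delta^2|\W_j|\,\|\Phi\|_n .
\end{equation}
Indeed we may take $\Phi$ radial in $x'$, and then its oscillation on each of these supports is at most $(\Delta+o(h))\|\Phi\|_n$.

For $t\in I_i$ define
\[
g_j=(u-\hat z)\,\one_{\{|x_1-\xi(t)|<2h_i,\ x'\in\W_j\}} .
\]

\begin{lem}\label{field}
Let $i\le N$ be large and $t\in I_i$.

{\rm(i)} For $|x_1-\xi|\le2h_i$ and $|x'|\le2h_i$ we have $v'=\sum_{j\ge i}\Gamma'*g_j+o(h_i^{1-\gamma})$.

{\rm(ii)} If $n\in\{i,i+1\}$ and $k\in\{n+1,n+2\}$, then $\big|\int\Phi\sum_{j\ge k}g_j\big|\le KD_k\|\Phi\|_n$.
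\end{lem}
\begin{proof}
We work at scale $i$. Outside $\bigcup_{j\ge i}\W_j$, all $Y_l$ with $l>i$ are constant on cells. There the flat barriers of Lemma \ref{crude} coincide with $\hat z$ in the layer, so $u-\hat z$ is negligible in this part of the layer. Outside the layer the barriers differ from $p$ by $O(i^{-2})$ on $\{\chi=1\}$. The contribution of $\hat z-p$ in the layer is $o(h_i^{1-\gamma})$, because it is weakly close to a function of $y_1$ and the rescaled kernels $G(x,\cdot)$ form a compact set in $L^1$. This proves (i).

For (ii), fix $j-i\ge1$. Apply Lemma \ref{sand} over $\W_j$, now replacing $Y_l$ by its supremum or infimum only for $l>i$. The residuals are negligible by Lemma \ref{crude}. At time $t$ the two barriers differ only in their main shocks. These are flat, and by \eqref{XY} they are at most $K\lambda^2h_j$ apart. So \eqref{zero} bounds the contribution of $u-z$ by $KD_j\|\Phi\|_n$.

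If $j\ge i+2$, then $z=\hat z$ in the layer. If $j=i+1$, then $z-\hat z$ is weakly negligible there, unless $i=N$ and $\iota=1$. In that case it equals $-\langle\hat X_i\rangle_j$ up to a negligible error, and \eqref{dip} applies. Finally, all the terms with $j\ge i+J$ together have $L^1$ norm at most $C\lambda^{J(d-1)}h_i^d$. For a fixed large $J$ they contribute at most $D_k\|\Phi\|_n$.
\end{proof}

\subsection{Transport of a corrugation}
Let $i\in\{n,n-1\}$ and $\rho=|x'|$. An \emph{$i$-profile} is a function $S$ on $\W_n$ with the following properties on each cell. It is $\ell$-periodic in $\rho$, and $|S'|\le K\lambda^2h/\ell$. Over a period it has the same distribution as $X_i$, and it takes almost every value at most twice. By equidistribution, $\langle S\rangle_n-\langle\hat X_i\rangle_n$ is weakly negligible. For $t\in I_i$, let $z[S]$ denote $z$ with its main shock moved to $\xi+S$.

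Let $w(t,y,\rho)$ be the radial component of $\sum_{j>n}\Gamma'*g_j$ at $x_1=\xi(t)+y$. Apply Lemma \ref{field}(ii) with $\Phi=\Gamma(x-\cdot)$ and with its derivatives. For $\rho\ge h$ we get
\begin{equation}\label{w}
|w|+h|\nabla w|\le KD_{n+1}h^{-d-\gamma}\le K\ell/t_n .
\end{equation}
Let $\tau$ be the left endpoint of $I_i$. On a cell with inner radius $\rho_\Omega$, put $\Theta^t(y)=c_i\int_\tau^tw(t',y,\rho_\Omega)\dd t'$.

\begin{lem}\label{pass}
Suppose that $(u-z[S])\chi$ is negligible over $\W_n$ at time $\tau$, for some $i$-profile $S$. Then the relation
\begin{equation}\label{shear}
S^t\big(\rho+\Theta^t(S(\rho))\big)=S(\rho)
\end{equation}
defines $i$-profiles $S^t$ for $t\in I_i$. Moreover $(u-z[S^t])\chi$ is negligible over $\W_n$, and $g_n$ is weakly negligible. For $i=n$ the hypothesis always holds, with $S=X_n$.
\end{lem}
\begin{proof}
We begin with the last claim. Over $\W_n$ the main shock of $z$ is flat until a time $t_{n+1}+O(n^3h)$. So the claim follows from Lemmas \ref{stab} and \ref{crude}.

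Since $|I_i|\le t_n/\lambda$, \eqref{w} gives $|\partial_y\Theta^t||S'|\le K\lambda\le\frac12$. Hence $\rho\mapsto\rho+\Theta^t(S(\rho))$ is bi-Lipschitz, and it commutes with translation by $\ell$. For every continuous function $\phi$,
\[
\int_0^\ell\phi(S^t)\dd\rho=\int_0^\ell\phi(S)\big(1+\partial_y\Theta^t(S)S'\big)\dd\rho=\int_0^\ell\phi(S)\dd\rho .
\]
Thus $S^t$ is an $i$-profile. It solves $\partial_tS^t+c_i\,w(t,S^t,\rho_\Omega)\,\partial_\rho S^t=0$.

Let $e$ be the restriction of $u-z[S^t]$ to the set that defines $g_n$, and let $\mathcal E=\int_{\R\times\W_n}|u-z[S^t]|\chi$. The difference $g_n-e$ is weakly negligible, so its field is $o(h^{1-\gamma})$. If $i=n-1$, the same is true of $g_{n-1}$, by the case $i=n$ of the lemma applied at scale $n-1$. By Lemma \ref{field}(i) and \eqref{w}, the radial component $v_\rho$ of $v'$ on the graph satisfies
\[
|v_\rho-w(t,S^t,\rho_\Omega)|\le|\Gamma*e|+o(h^{1-\gamma}).
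\]
The residual of the main shock per unit time is therefore at most
\[
C\int_{\W_n}\big(|\Gamma*e|(\xi+S^t,x')+o(h^{1-\gamma})\big)\,|\partial_\rho S^t|\dd x' .
\]
For fixed $x_1$, $\Gamma*e$ varies by $O(\ell^{1-\gamma})=o(h^{1-\gamma})$ over one period in $\rho$. On each period we change variables from $\rho$ to $x_1=\xi+S^t(\rho)$, with multiplicity at most two. The last integral is then bounded by
\[
\frac C\ell\int_{\{|x-\xi e_1|\le3h\}}|\Gamma*e|+o\Big(\frac{h^{d+1-\gamma}}\ell\Big)\le\frac{C\|e\|_1+o(h^d)}{t_n}.
\]
Lemmas \ref{stab} and \ref{crude} give $\mathcal E(t)\le o(h^d)+Ct_n^{-1}\int_\tau^t\mathcal E$. By Gronwall's lemma, $\mathcal E=o(h^d)$ on $I_i$.
\end{proof}

\subsection{Propagation between scales and proof of Theorem \ref{T2}}
We say that $u$ has property $(\mathsf P_n)$ if, for a.e.\ $t\in I_{n-1}$ and all $\Phi$,
\begin{equation}\label{Pn}
\Big|\int\Phi\,g_n+\iota\,D_n\,\partial_1\Phi(\xi(t)e_1)\Big|\le\sqrt\lambda\,D_n\|\Phi\|_{n-1}.
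\end{equation}

\begin{pro}\label{ind}
If $\lambda$ is small, there is $n_0$, independent of $N$, $\iota$ and $u$, such that $(\mathsf P_n)$ holds for $n_0\le n\le N$.
\end{pro}
\begin{proof}
Over $\W_{N+1}$ the staircase $z$ is flat, so $u-z$ is negligible there. Up to a negligible error, $g_{N+1}=-\iota\langle\hat X_N\rangle_{N+1}$ on $I_N$. Thus \eqref{dip} gives $(\mathsf P_{N+1})$.

Assume $(\mathsf P_{n+1})$. Use it with $\Phi=\Gamma_2(x-\cdot)$, and bound the terms $j\ge n+2$ by Lemma \ref{field}(ii). For $t\in I_n$ and $y,\rho\in[h,(1+\lambda)h]$ we find
\[
\big|w-\iota\,\partial_1\Gamma_2(e_1+e_2)\,D_{n+1}h^{-d-\gamma}\big|\le K\sqrt\lambda\,D_{n+1}h^{-d-\gamma}.
\]
Let $\Theta$ and $S_*$ be the shift and the profile given by Lemma \ref{pass} at the end of $I_n$. Since $|I_n|=(1-\lambda+o(1))t_n$, the choice \eqref{ell} of $\ell$ gives, for a fixed sign,
\begin{equation}\label{shift}
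|\Theta\pm\iota\ell/2|\le K\sqrt\lambda\,\ell,\qquad S_*(\rho)=h+\lambda^2h\,\psi\Big(\frac{\rho-\Theta(S_*(\rho))}\ell\Big).
\end{equation}
Evolve $z[S_*]$ by \eqref{fr} through the gap between $I_n$ and $I_{n-1}$. The gap has length $O(n^4h)$, so the residual is negligible by Lemma \ref{crude}. During this time the $n$-th weak shock is absorbed. By conservation of mass, the main shock emerges at $\xi+X_{n-1}+\frac{a_n-b}{a_{n-1}-b}(S_*-X_n)$. Hence, by \eqref{X}, $(u-z[\tilde S])\chi$ is negligible over $\W_n$ at the beginning of $I_{n-1}$, where
\[
\tilde S=(S_*-h)-\lambda^2h\,\psi(\rho/\ell-\tfrac12).
\]

Let $\iota=0$. By \eqref{shift}, the two terms of $\tilde S$ have disjoint supports if $\lambda$ is small. So $\tilde S$ is an $(n-1)$-profile. By Lemma \ref{pass}, $g_n$ is weakly negligible on $I_{n-1}$. The rescaled test functions with $\|\Phi\|_{n-1}\le1$ are equicontinuous, so \eqref{Pn} holds for large $n$.

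Let $\iota=1$. Now \eqref{shift} gives $|\tilde S|\le\Delta:=K\lambda^{5/2}h$, and $\tilde S$ has mean zero over a period. Apply Lemma \ref{sand} on $I_{n-1}$ with $Z=z[\tilde S]$ and $Z^\pm=z[\pm\Delta]$. Up to negligible errors, $u-z[0]$ is supported in $|x_1-\xi|\le\Delta$ and has zero integral over each cell. By \eqref{zero}, its contribution to $\int\Phi g_n$ is at most $K\lambda D_n\|\Phi\|_{n-1}$. The remaining part $z[0]-\hat z$ equals $-\langle\hat X_{n-1}\rangle_n$ up to a negligible error. By \eqref{dip}, the left-hand side of \eqref{Pn} is at most $K\lambda D_n\|\Phi\|_{n-1}$. This suffices if $K\lambda\le\sqrt\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $\lambda$ as in Proposition \ref{ind}, with $3\sqrt\lambda<\frac14$. Fix $n\ge n_0$ such that $t_{n-1}<T$. Let $\Phi=h_{n-1}\sin((x_1-\xi(t))/h_{n-1})$, so that $\|\Phi\|_{n-1}\le3$, and put
\[
\mathcal J(u)=-\frac1{D_n|I_{n-1}|}\int_{I_{n-1}}\!\int\Phi\,g_n .
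\]
This functional does not depend on $N$ or $\iota$, and it is continuous on $L^1_{\rm loc}$. By Proposition \ref{ind}, $|\mathcal J(u)-\iota|\le3\sqrt\lambda$ for all the solutions considered above with $N\ge n$.

By Proposition \ref{visc}, all vanishing viscosity limits with datum $u_0^{N,\iota}$ are such solutions. Hence there is $\varepsilon_N<1/N$ such that the solutions of \eqref{ve} with data $u_0^{N,0}$ and $u_0^{N,1}$ satisfy $\mathcal J<\frac14$ and $\mathcal J>\frac34$, respectively. Let $\mu\in[\frac14,\frac34]$. By continuous dependence for \eqref{ve}, some convex combination of the two data gives a viscous solution with $\mathcal J=\mu$. Now let $N\to\infty$. By \eqref{conv} and Proposition \ref{visc}, a subsequence converges to an entropy solution with datum $u_0$ and $\mathcal J=\mu$. Different values of $\mu$ give solutions which differ on $(0,T)$. If $m\ne2$, all the data are nonnegative, and hence so are the solutions.
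\end{proof}

\appendix
\section{}
\begin{proof}[Proof of Lemma \ref{linear}]
Let $P^r$ be the right-hand side of \eqref{lin} with $\Gamma*W$ replaced by $\Gamma_r*W$. It differs from the full operator by the smoothing operator $\mathcal K_r$. By symbolic calculus, after conjugation with $e^\phi(1-\Delta)^{k/2}$ the real part of its Weyl symbol is, for large frequencies $\xi$,
\[
-U|\xi|^\gamma+V\cdot\nabla\phi+b_k(\tau,y,\xi)+\text{terms of negative order}.
\]
Here $b_k$ has order zero and $|b_k|\le C(k)\|\nabla V\|_\infty$. The terms of order $\gamma-1$ do not appear because they are purely imaginary.

The Fefferman--Phong inequality \cite{FP} implies that a nonnegative symbol of order $\gamma$ defines a quadratic form bounded below by $-C\|g\|^2_{H^{(\gamma-2)/2}}$. We apply it to $U(|\xi|^\gamma-A)$, cut off to large frequencies, and we apply G{\aa}rding's inequality to $b_k$. All the remainders are negative Sobolev norms of $g$, and interpolation gives \eqref{gar}.

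With $\phi=0$, the same computation gives $H^k$ energy estimates for \eqref{lin}, for $P^r$ and for its adjoint. Adding $\varepsilon\Delta$ and letting $\varepsilon\to0$ produces unique smooth solutions. Supports remain compact, because outside a compact set these are transport equations.

The adjoint of $P^r$ is
\[
\varphi\mapsto V\cdot\nabla\varphi(y)+\mathrm{p.v.}\!\int(\varphi(x)-\varphi(y))\,j(x,y)\dd x,\qquad j(x,y)=-\dv_x\big(U(x)\Gamma_r(x-y)\big).
\]
Since $U\ge0$, we have $|\nabla U|^2\le2\|D^2U\|_\infty U$. With $z=x-y$, and using $\chi_0'\le0$, we obtain
\[
j\ge c_{d,s}\chi_0(|z|/r)\,\frac{\gamma U(x)-|\nabla U(x)||z|}{|z|^{d+\gamma}}\ge-C\|D^2U\|_\infty\,\chi_0(|z|/r)\,|z|^{2-d-\gamma}.
\]
By the maximum principle, the supremum norm of solutions of the adjoint equation grows at a rate at most $C\|D^2U\|_\infty r^{2-\gamma}$. By duality the evolution $M^r$ generated by $P^r$ satisfies the same bound in $L^1$. Finally, $\mathcal K_r$ is bounded on $L^1$ by $C_r\|U\|_{W^{1,1}}$. Duhamel's formula now gives (i) and (ii).
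\end{proof}

\section{}
Let $0<\gamma<1$, and let $f$ and $\Gamma$ have their original signs. Put $f_\varepsilon(u)=(u^2+\varepsilon^2)^{(m-1)/2}-\varepsilon^{m-1}$ and consider
\begin{equation}\label{ve}
u_t+\dv(f_\varepsilon(u)\,\Gamma*u)=\varepsilon\Delta u .
\end{equation}

\begin{pro}\label{visc}
For data in $L^1\cap L^\infty$, equation \eqref{ve} has a unique global bounded solution, which depends continuously on the datum. The evolution preserves nonnegativity and radial symmetry in $x'$, and does not increase the $L^1$ and $L^\infty$ norms. If $\varepsilon_j\to0$ and the data converge to $u_0$ in $L^1\cap L^\infty$, then a subsequence of the solutions converges in $L^1_{\rm loc}$ to an entropy solution with datum $u_0$.
\end{pro}
\begin{proof}
The map $u\mapsto f_\varepsilon(u)\,\Gamma*u$ is locally Lipschitz on $L^1\cap L^\infty$. Duhamel's formula therefore gives local well-posedness and smoothness for $t>0$, and uniqueness gives the symmetry. Since $f_\varepsilon(0)=0$, $u$ solves a linear Fokker--Planck equation with bounded drift. This yields the $L^1$ bound and the preservation of sign. The $L^\infty$ bound holds because $f_\varepsilon(u)\Lambda^\gamma u$ is nonnegative at a maximum and nonpositive at a minimum. So the solution is global.

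Let $P_\varepsilon'=f_\varepsilon$. Multiplying \eqref{ve} by $u$ gives
\[
\int_0^\infty\!\!\iint\frac{(P_\varepsilon(u(x))-P_\varepsilon(u(y)))(u(x)-u(y))}{|x-y|^{d+\gamma}}\dd x\dd y\dd t\le C .
\]
The limit of $P_\varepsilon$ is strictly increasing. Hence, for each $\delta>0$ and small $\varepsilon$, we have $|k-k'|\le\delta+C_\delta(P_\varepsilon(k)-P_\varepsilon(k'))(k-k')$ on bounded sets. So $u$ differs from its spatial mollification at scale $r$ by at most $C\delta+C_\delta r^\gamma$ in $L^1_{\rm loc}$. By the equation, these mollifications are uniformly Lipschitz in $(t,x)$ for fixed $r$. This gives compactness in $L^1_{\rm loc}$, and the velocities converge boundedly.

Solutions of \eqref{ve} satisfy
\[
\partial_t\eta^\pm+\dv(q_\varepsilon^\pm v)+f_\varepsilon(k)\,\dot\eta^\pm\Lambda^\gamma u\le\varepsilon\Delta\eta^\pm ,
\]
and $\dot\eta^\pm\Lambda_{\le r}u\ge\Lambda_{\le r}\eta^\pm$ by convexity. We can pass to the limit for every $k$ such that the level set $\{u=k\}$ of the limit has measure zero. The remaining $k$ are reached from above for $\eta^+$ and from below for $\eta^-$.
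\end{proof}

\begin{thebibliography}{99}
\bibitem{ABC} D. Albritton, E. Bru\'e, M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. 196 (2022).
\bibitem{Al} N. Alibaud, \emph{Entropy formulation for fractal conservation laws}, J. Evol. Equ. 7 (2007).
\bibitem{AA} N. Alibaud, B. Andreianov, \emph{Non-uniqueness of weak solutions for the fractal Burgers equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010).
\bibitem{BIK} P. Biler, C. Imbert, G. Karch, \emph{The nonlocal porous medium equation: Barenblatt profiles and other weak solutions}, Arch. Ration. Mech. Anal. 215 (2015).
\bibitem{BKM} P. Biler, G. Karch, R. Monneau, \emph{Nonlinear diffusion of dislocation density and self-similar solutions}, Comm. Math. Phys. 294 (2010).
\bibitem{Br} A. Bressan, \emph{An ill posed Cauchy problem for a hyperbolic system in two space dimensions}, Rend. Sem. Mat. Univ. Padova 110 (2003).
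\bibitem{CSV} L. Caffarelli, F. Soria, J. L. V\'azquez, \emph{Regularity of solutions of the fractional porous medium flow}, J. Eur. Math. Soc. 15 (2013).
\bibitem{CV} L. Caffarelli, J. L. V\'azquez, \emph{Nonlinear porous medium flow with fractional potential pressure}, Arch. Ration. Mech. Anal. 202 (2011).
\bibitem{Ch} A. Chodron de Courcel, \emph{Well-posedness of multidimensional nonlocal conservation laws with nonlinear mobility and bounded force}, arXiv:2512.13535.
\bibitem{CE} A. Chodron de Courcel, C. Elbar, \emph{On a repulsion model with Coulomb interaction and nonlinear mobility}, arXiv:2510.16894.
\bibitem{DQRV} A. de Pablo, F. Quir\'os, A. Rodr\'iguez, J. L. V\'azquez, \emph{A general fractional porous medium equation}, Comm. Pure Appl. Math. 65 (2012).
\bibitem{DM} M. Dolce, G. Mescolini, \emph{Self-similar instability and non uniqueness of vanishing viscosity solutions for the forced 2D Euler equations}, preprint (2024).
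\bibitem{Du} M. Duerinckx, \emph{Mean-field limits for some Riesz interaction gradient flows}, SIAM J. Math. Anal. 48 (2016).
\bibitem{FP} C. Fefferman, D. H. Phong, \emph{On positivity of pseudo-differential operators}, Proc. Nat. Acad. Sci. USA 75 (1978).
\bibitem{Go} K. K. Golovkin, \emph{Nonuniqueness of the solutions of certain boundary problems for the equations of hydromechanics}, USSR Comput. Math. Math. Phys. 4 (1964).
\bibitem{GMP} G. Grillo, M. Muratori, F. Punzo, \emph{Fractional porous media equations: existence and uniqueness of weak solutions with measure data}, Calc. Var. Partial Differential Equations 54 (2015).
\bibitem{JS} H. Jia, V. \v Sver\'ak, \emph{Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal. 268 (2015).
\bibitem{KL} G. Keller, C. Liverani, \emph{Stability of the spectrum for transfer operators}, Ann. Scuola Norm. Sup. Pisa 28 (1999).
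\bibitem{Kr} S. N. Kru\v zkov, \emph{First order quasilinear equations in several independent variables}, Mat. Sb. 81 (1970).
\bibitem{LMS} S. Lisini, E. Mainini, A. Segatti, \emph{A gradient flow approach to the porous medium equation with fractional pressure}, Arch. Ration. Mech. Anal. 227 (2018).
\bibitem{Pi} M. Pierre, \emph{Uniqueness of the solutions of $u_t-\Delta\varphi(u)=0$ with initial datum a measure}, Nonlinear Anal. 6 (1982).
\bibitem{Se} S. Serfaty, \emph{Mean field limit for Coulomb-type flows}, Duke Math. J. 169 (2020).
\bibitem{STV} D. Stan, F. del Teso, J. L. V\'azquez, \emph{Existence of weak solutions for a general porous medium equation with nonlocal pressure}, Arch. Ration. Mech. Anal. 233 (2019).
\bibitem{STV2} D. Stan, F. del Teso, J. L. V\'azquez, \emph{Porous medium equation with nonlocal pressure}, arXiv:1801.04244.
\bibitem{Vi} M. Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, I and II}, arXiv:1805.09426, arXiv:1805.09440.
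\bibitem{ZXC} X. Zhou, W. Xiao, J. Chen, \emph{Fractional porous medium and mean field equations in Besov spaces}, Electron. J. Differential Equations (2014).
\end{thebibliography}

\end{document}
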